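\documentclass[11pt,reqno]{amsproc}

\title[]{A Causal Gauge and Uniqueness for Impulsive Gravitational Waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{times}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{rem}{Remark}

\newcommand{\pa}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\Rr}{{\mathbb R}}
\newcommand{\bD}{{\mathbb D}}
\newcommand{\bS}{{\mathbb S}}
\newcommand{\bT}{{\mathbb T}}
\newcommand{\bK}{{\mathbb K}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Riem}{\operatorname{Riem}}
\newcommand{\supp}{\operatorname{supp}}
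\newcommand{\id}{\operatorname{id}}

\begin{document}
\begin{abstract}
We prove that a Lipschitz solution of the Einstein vacuum equations whose curvature is no more singular than a Dirac mass on a hypersurface is determined, within this class and up to isometry, by its Cauchy data. Data that have one globally hyperbolic development in the class have a unique maximal one. The results hold in every spacetime dimension greater than two and for any finite number of interacting impulsive waves, without symmetry, smallness or gauge assumptions.
\end{abstract}

\maketitle

\section{Introduction}
The Einstein vacuum equations for a Lorentzian metric in dimension $n+1\ge 3$,
\begin{equation}\label{ein}
\Ric(g)=\lambda g,
\end{equation}
with $\lambda$ a constant, have weak solutions that describe sharp gravitational fronts. The simplest is the plane impulsive wave of Penrose \cite{pen},
\[
g=-2\,du\,dv+(1-u_+)^2dy_1^2+(1+u_+)^2dy_2^2,\qquad u<1,
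\]
where $u_+=\max(u,0)$ and $\lambda=0$. This metric is Lipschitz continuous, and its curvature is a Dirac mass on the null hypersurface $u=0$. Khan and Penrose \cite{kp} found an explicit solution in which two such waves collide. We ask whether spacetimes of this regularity are determined by their Cauchy data.

The difference $h=g_2-g_1$ of two solutions obeys an equation of the form
\begin{equation}\label{introdiff}
\pa_\alpha(g_1^{\alpha\beta}\pa_\beta h_{\mu\nu})+\big(\pa(b_1h)+b_2\,\pa h+b_3h\big)_{\mu\nu}=\pa_\mu W_\nu+\pa_\nu W_\mu,
\end{equation}
where $b_1$ and $b_2$ are as rough as the Christoffel symbols. The right-hand side contains second derivatives of $h$, and is usually removed by passing to wave coordinates. But a wave equation with Lipschitz coefficients provides no pointwise bound on the gradients of its solutions, so these coordinates are not available. There is a second difficulty, which persists in any coordinates. When $b_1$ jumps, $\pa(b_1h)$ is not in $L^2$, and the energy estimate in $H^1$ fails. When $b_2$ jumps, $b_2\pa h$ is not controlled by the $L^2$ norm of $h$, and the estimate one derivative lower fails as well.

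Uniqueness up to isometry for smooth solutions is due to Choquet-Bruhat \cite{cb} and, in the large, to Choquet-Bruhat and Geroch \cite{cbg}. It was extended to metrics in $H^s$, $s>\frac n2+1$, through the work of Hughes, Kato and Marsden \cite{hkm} and an argument of Planchon and Rodnianski; see Chru\'sciel \cite{chr}, who proved the global theorem for integer $s$ in this range. For $n=3$ the existence theory reaches $H^s$, $s>2$ \cite{kr,st}, and the time of existence is controlled by the curvature in $L^2$ \cite{krs}. An impulsive wave is not even in $H^{3/2}$. Luk and Rodnianski \cite{lr1,lr2} proved existence and uniqueness for the characteristic problem with one or two impulsive waves. They work in a double null gauge, with several additional derivatives along the spheres of the foliation, and this structure is absent when three waves meet. Luk and Van de Moortel \cite{lv1,lv2} constructed solutions with three small interacting waves in polarized $U(1)$ symmetry. Their proof is by compactness and, as they point out, does not give uniqueness.

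In this paper we prove uniqueness for all Lipschitz solutions whose curvature, mollified at scale $\eps$, obeys locally
\begin{equation}\label{introcond}
\int_{B_r}|\rho_\eps*\Riem(g)|^2\le C\,\frac{r^n}{\eps}
\end{equation}
on spacetime balls of radius $r$. A Dirac mass on a hypersurface has exactly this size. Theorem \ref{local} states that two such solutions which induce the same metric and second fundamental form on a spacelike hypersurface are isometric near it. Theorem \ref{global} is the Choquet-Bruhat--Geroch theorem for this class. Condition \eqref{introcond} is invariant under $C^{1,1}$ changes of coordinates, and it refers to no foliation and to no preferred directions. It holds for all $C^{1,1/2}$ metrics, in particular for all $C^2$ metrics. It holds for Lipschitz metrics whose curvature is bounded, or in $L^\infty_tL^n_x$, away from finitely many Lipschitz hypersurfaces, however these intersect. The Penrose, Khan--Penrose and Luk--Van de Moortel solutions are included. We prove no existence theorem, and we do not treat Lipschitz solutions that violate \eqref{introcond}.

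The proof uses a gauge obtained by averaging axial gauges over a cone of timelike directions. Each axial gauge is causal, but loses a derivative. The average is still causal, and it recovers the metric from the curvature with a gain of two derivatives. It comes with a singular integral projection that annihilates the right-hand side of \eqref{introdiff}, at the price of a commutator. We then estimate $h$ in $H^{1/2}$, halfway between the two estimates that fail. In this space a jump costs one logarithm, and one logarithm can be absorbed.

Several ingredients are borrowed. The comparison of rough solutions after composing each with its own diffeomorphism, with a commutator estimate to prevent the loss of a derivative, is used for fluids by Constantin and Sun \cite{csun} and Constantin \cite{con}. Averaging over rays to obtain kernels supported in a cone is a known device; see Isett, Mao, Oh and Tao \cite{imot} for a general theory. Related linear potentials are used in quantum field theory \cite{mrs}. A different spacetime gauge that gains a derivative, defined by an elliptic equation, was recently introduced by Braun \cite{braun}. The absorption of the logarithm follows Yudovich \cite{yud} and Colombini and Lerner \cite{cl}, and the special role of $H^{1/2}$ for rough wave operators appears in \cite{cdfm}. The gluing of developments follows the plan of \cite{cbg} and Sbierski \cite{sb}, with the steps that use geodesics replaced.

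Section \ref{setting} defines the solutions, their Cauchy data and the gauge. Section \ref{linear} contains the linear estimates. In Section \ref{diff} we put two solutions in the gauge, bound their difference, and prove local uniqueness. Section \ref{max} passes from local to global uniqueness.

\section{The Einstein equations and the averaged axial gauge}\label{setting}
We write $N=n+1\ge3$ and $z=(t,x)\in\Rr^N$, and we fix $p=4N$. Greek indices run from $0$ to $n$, Latin ones from $1$ to $n$. Derivatives $\pa$, balls, convolutions and function spaces are taken in all $N$ variables. The Minkowski metric is $m$. Manifolds are Hausdorff and second countable, with $C^{1,1}$ atlases. An isometry is a $C^{1,1}$ diffeomorphism that preserves the metric and the time orientation.

For a covector field $\xi$ and a symmetric tensor field $h$ let
\[
(\bD\xi)_{\mu\nu}=\pa_\mu\xi_\nu+\pa_\nu\xi_\mu,\qquad
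(\bS h)_{\mu\alpha\nu\beta}=\pa_\alpha\pa_\beta h_{\mu\nu}+\pa_\mu\pa_\nu h_{\alpha\beta}-\pa_\mu\pa_\beta h_{\alpha\nu}-\pa_\alpha\pa_\nu h_{\mu\beta}.
\]
The Riemann and Ricci tensors are given by
\begin{align}
-2\Riem(g)&=\bS g+Q(g,\pa g),\label{riem}\\
-2\Ric(g)&=\pa_\alpha(g^{\alpha\beta}\pa_\beta g)-\bD W(g)+Q'(g,\pa g),\label{ric}
\end{align}
where $W(g)_\nu=g^{\alpha\beta}(\pa_\beta g_{\alpha\nu}-\frac12\pa_\nu g_{\alpha\beta})$, and $Q,Q'$ are quadratic in $\pa g$ with coefficients smooth in $g$. These formulas define continuous maps from metrics in $W^{1,p}_{loc}$ to $H^{-1}_{loc}$ (compare \cite{gt}), and we understand \eqref{ein} in this sense. A $W^{2,p}_{loc}$ diffeomorphism $\psi$ acts on compactly supported $H^1$ tensor densities, and by duality on $H^{-1}_{loc}$ tensors. Approximating $g$ in $W^{1,p}_{loc}$ and $\psi$ in $W^{2,p}_{loc}$ by smooth objects, we see that $\Riem$ and $\Ric$ commute with $\psi^*$, and that the Christoffel symbols $\Gamma$ of $g$ and $\Gamma'$ of $g'=\psi^*g$ obey almost everywhere
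\begin{equation}\label{chris}
\pa_\mu\pa_\nu\psi^\alpha={\Gamma'}^{\beta}_{\mu\nu}\,\pa_\beta\psi^\alpha-(\Gamma^\alpha_{\beta\sigma}\circ\psi)\,\pa_\mu\psi^\beta\,\pa_\nu\psi^\sigma.
\end{equation}

We measure the curvature using the Morrey norm
\[
\|f\|_{\cM}^2=\sup_{z\in\Rr^N,\ 0<r\le1}r^{-n}\int_{B_r(z)}|f|^2.
\]
By H\"older's inequality $L^q\subset\cM$ for $2N\le q\le\infty$. Convolution with an $L^1$ kernel, multiplication by a bounded function and composition with a bi-Lipschitz map are bounded on $\cM$. Fix $0\le\rho\in C_c^\infty(B_1)$ of integral one and put $\rho_\eps=\eps^{-N}\rho(\cdot/\eps)$. Let $\cI$ be the space of tempered distributions $R$ with
\[
\sup_{0<\eps\le1}\eps^{1/2}\|\rho_\eps*R\|_{\cM}<\infty .
\]
A distribution on an open set is in $\cI_{loc}$ if its products with test functions are in $\cI$.

\begin{defi}
An \emph{admissible solution} is a time-oriented, locally Lipschitz Lorentzian metric that solves \eqref{ein} and whose curvature components belong to $\cI_{loc}$. A metric given only on one side $t\ge0$ of a hypersurface is admissible if it is Lorentzian and locally Lipschitz up to $t=0$, it solves \eqref{ein} for $t>0$, and its curvature components there are restrictions of elements of $\cI_{loc}$ defined across $t=0$.
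\end{defi}
Lemma \ref{class} below shows that the definition depends neither on $\rho$ nor on the chart.

The second fundamental form of a given hypersurface has no meaning for a general Lipschitz metric, but it does for a solution. Let $g$ be a Lipschitz solution, one-sided or two-sided, near the spacelike hypersurface $\Sigma=\{t=0\}$, with $t$ increasing to the future. We call \emph{tangential} any linear combination of the $\pa_ig_{\mu\nu}$ with coefficients smooth in $g$. Tangential terms are weak-$*$ continuous functions of $t$ with values in $L^\infty_x$. By \eqref{ric}, the time derivative of
\[
A_{\mu\nu}=g^{0\beta}\pa_\beta g_{\mu\nu}-\delta^0_\mu W(g)_\nu-\delta^0_\nu W(g)_\mu
\]
is a sum of bounded functions and their spatial derivatives. So $A$ is weak-$*$ continuous in $t$ too. Modulo tangential terms,
\begin{equation}\label{flux}
A_{ij}=g^{00}\pa_tg_{ij},\qquad A_{0j}=-g^{0i}\pa_tg_{ij},\qquad A_{00}=g^{ij}\pa_tg_{ij},\qquad \Gamma^0_{ij}=-\tfrac12g^{00}\pa_tg_{ij}.
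\end{equation}
Therefore $\Gamma^0_{ij}$ is weak-$*$ continuous in $t$, and we define the \emph{Cauchy data} by
\[
\bar g_{ij}=g_{ij}\big|_{t=0},\qquad k_{ij}=(-g^{00})^{-1/2}\,\Gamma^0_{ij}\big|_{t=0}.
\]
They are the usual ones wherever $g$ is $C^1$. Note from \eqref{flux} that $A|_{t=0}$ is determined by $g|_{t=0}$ and $k$.

Let us check that $k$ is a tensor on $\Sigma$. Say that a bounded function $f$ has trace $f_0(x)$ if $f(\eps t,x)\rightharpoonup f_0(x)$ weak-$*$ in $(t,x)$ as $\eps\downarrow0$. Traces are compatible with multiplication by continuous functions. They are also compatible with a $C^{1,1}$ change of coordinates $\psi$ that preserves $\Sigma$ and its sides, because the rescaled maps $(\eps^{-1}\psi^0(\eps t,x),\psi^i(\eps t,x))$ and their Jacobian determinants converge locally uniformly. The Lipschitz functions $\pa_j\psi^0$ vanish on $\Sigma$, so $\pa_i\pa_j\psi^0$ has trace zero. Taking traces in \eqref{chris} gives
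\[
\pa_t\psi^0\,{\Gamma'}^0_{ij}=(\Gamma^0_{ls}\circ\psi)\,\pa_i\psi^l\,\pa_j\psi^s\quad\text{on }\Sigma.
\]
Since $g^{00}\circ\psi=(\pa_t\psi^0)^2(g')^{00}$ on $\Sigma$, this says that $k'=\psi^*k$.

We now describe the gauge. Let $\cC=\{|x|\le t\}$, and fix $\chi\in C_c^\infty$ of integral one, supported in the interior of $\cC\cap\{t\ge1\}$. For $v\in\supp\chi$ the first two powers of the retarded inverse of $\pa_v=v^\alpha\pa_\alpha$ are
\[
I_v^lf(z)=\int_0^\infty s^{l-1}f(z-sv)\,ds,\qquad l=1,2.
\]
With a subscript $v$ denoting contraction with $v$, we set
\[
(\bT_vh)_\nu=I_vh_{v\nu}-\tfrac12\pa_\nu I_v^2h_{vv}.
\]
From $(\bD\xi)_{v\nu}=\pa_v\xi_\nu+\pa_\nu\xi_v$ and $(\bD\xi)_{vv}=2\pa_v\xi_v$ we get $\bT_v\bD\xi=\xi$. Moreover
\[
(h-\bD\bT_vh)_{\mu\nu}=I_v^2\big(\pa_v^2h_{\mu\nu}-\pa_v\pa_\mu h_{v\nu}-\pa_v\pa_\nu h_{v\mu}+\pa_\mu\pa_\nu h_{vv}\big)=I_v^2(\bS h)_{\mu v\nu v}.
\]
This is the representative of $h$ in the axial gauge $h_{v\nu}=0$. We average over $v$:
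\[
\bT h=\int\chi(v)\,\bT_vh\,dv,\qquad (\bK R)_{\mu\nu}=\int\chi(v)\,I_v^2R_{\mu v\nu v}\,dv,\qquad \bP h=h-\bD\bT h.
\]
The two identities above imply
\begin{equation}\label{proj}
\bP\bD=0,\qquad \bP^2=\bP,\qquad \bP=\bK\bS.
\end{equation}
We will choose coordinates in which the difference of two solutions satisfies $\bP h=h$.

\section{Bounds on curvatures, products and commutators}\label{linear}
We use a Littlewood--Paley decomposition. The symbol of $S_j$ is $\varphi(2^{-j}\zeta)$, where $\varphi$ is smooth, equal to $1$ for $|\zeta|\le1$ and to $0$ for $|\zeta|\ge2$. We put $\Delta_0=S_0$ and $\Delta_j=S_j-S_{j-1}$. For $\gamma\ge1$ we use the norms
\[
\|u\|_{s,\gamma}=\big\|(\gamma^2+|\zeta|^2)^{s/2}\,\widehat u\big\|_{L^2(\Rr^N)}.
\]
Conjugation by the weight $e^{-\gamma t}$ is denoted by $\bP_\gamma=e^{-\gamma t}\bP e^{\gamma t}$, and similarly for the other operators; $\pa^\gamma=\pa+\gamma\,dt$ is the conjugated gradient. We also need
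\[
\|F\|_*=\|F\|_{L^2}+\|F\|_{L^p},\qquad \|\xi\|_{(1)}=\|\xi\|_{L^\infty}+\|\pa\xi\|_*,\qquad \|\xi\|_{(2)}=\|\xi\|_{(1)}+\|\pa^2\xi\|_*.
\]
The first two lemmas concern the class $\cI$.

\begin{lemma}\label{class}
A tempered distribution $R$ is in $\cI$ if and only if $\|\Delta_jR\|_{\cM}\le C2^{j/2}$ for all $j\ge0$, and if and only if for each $0<\eps\le1$ it can be written as
\begin{equation}\label{dec}
R=\pa_\alpha U_\eps^\alpha+V_\eps,\qquad \|U_\eps\|_{\cM}\le C\eps^{1/2},\qquad \|V_\eps\|_{\cM}\le C\eps^{-1/2}.
\end{equation}
If $R\in\cI\cap W^{-1,p}$, then $U_\eps$ can be chosen bounded in $L^p$ uniformly in $\eps$. The class $\cI_{loc}$ is preserved by multiplication by Lipschitz functions and by $C^{1,1}$ changes of coordinates.
\end{lemma}

\begin{lemma}\label{examples}
The following belong to $\cI_{loc}$:

\noindent (a) measures $\mu$ with $|\mu|(B_r)\le Cr^n$ for all balls;

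\noindent (b) first derivatives of $C^{0,1/2}$ functions;

\noindent (c) functions that are locally in $L^\infty_tL^n_x$;

\noindent (d) distributions $R=\pa_\alpha F^\alpha+F'$, with $F,F'$ bounded, that have the following property. There is a finite union $Z$ of closed Lipschitz hypersurfaces whose complement is a finite disjoint union of open sets $O_l$, and $R$ agrees on each $O_l$ with some $R_l\in\cI_{loc}$ defined across $Z$.
\end{lemma}

The next three propositions provide the bounds for the gauge, for the lower order terms, and for the principal part of the equation.

\begin{prop}\label{gaugeop}
The operator $\bT$ is a convolution with a kernel supported in $\cC$ and bounded by $C|z|^{1-N}$. The symbols of $\bP_\gamma$, $\bT_\gamma$, $\bK_\gamma$ are smooth functions of $(\zeta,\gamma)\ne0$, $\gamma\ge0$, homogeneous of degrees $0$, $-1$, $-2$. The identities \eqref{proj} hold for the symbols for every $\gamma\ge0$. Furthermore
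\begin{equation}\label{tbound}
\|\bT F\|_{(1)}\le C\|F\|_*,\qquad \|\bT F\|_{(2)}\le C(\|F\|_*+\|\pa F\|_*).
\end{equation}
\end{prop}

\begin{prop}\label{mult}
Suppose that $\|\Delta_jf\|_{\cM}\le2^{-j/2}$ for all $j\ge0$. Then, for $J\ge1$ and $\gamma\ge1$,
\begin{equation}\label{trunc}
\|S_Jf\|_{L^\infty}\le CJ,\qquad \sup_z\|f-S_Jf\|_{L^4(B_1(z))}\le C2^{-J/4},
\end{equation}
and
\begin{equation}\label{multb}
\|(S_Jf)u\|_{\pm1/2,\gamma}\le CJ\|u\|_{\pm1/2,\gamma}.
\end{equation}
\end{prop}

\begin{prop}\label{wave}
Let $a^{\alpha\beta}$ be symmetric and smooth with bounded derivatives, with $\|a-m^{-1}\|_{L^\infty}$ smaller than a dimensional constant and $\|\pa a\|_{L^\infty}\le L$. Let $\gamma\ge1$.

\noindent (A) If $q$ is a Fourier multiplier whose symbol obeys $|\pa_\zeta^l q|\le C_l(\gamma+|\zeta|)^{-l}$ for all $l\ge0$, then
\begin{equation}\label{comm}
\|[a^{\alpha\beta},q]u\|_{1/2,\gamma}\le CL\|u\|_{-1/2,\gamma}.
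\end{equation}

\noindent (B) If $\gamma\ge CL$ and $u\in H^2(\Rr^N)$, then
\begin{equation}\label{energy}
\gamma\|u\|_{1/2,\gamma}\le C\|\pa^\gamma_\alpha(a^{\alpha\beta}\pa^\gamma_\beta u)\|_{-1/2,\gamma}.
\end{equation}
The constants depend only on $n$ and, in (A), on the $C_l$.
\end{prop}

\noindent{\bf Proof of Lemma \ref{class}.}
Choose $0<c\le1$ so that $\widehat\rho\ne0$ on $|\zeta|\le2c$. Then $\Delta_jR$ is the convolution of $\rho_{c2^{-j}}*R$ with a kernel that is bounded in $L^1$ uniformly in $j$. So $R\in\cI$ implies the dyadic bound. Given the dyadic bound and $2^{-J-1}<\eps\le2^{-J}$, we take
\[
V_\eps=S_JR,\qquad U_\eps=\sum_{j>J}\pa\,\Delta^{-1}\Delta_jR,
\]
where $\Delta$ is the Euclidean Laplacian. The $j$-th term has norm at most $C2^{-j/2}$ in $\cM$, and \eqref{dec} follows. When $R\in W^{-1,p}$, the Mikhlin multiplier theorem bounds $U_\eps$ in $L^p$. Convolving \eqref{dec} with $\rho_\eps$ shows that \eqref{dec} implies $R\in\cI$. Finally, \eqref{dec} is preserved by Lipschitz factors because $f\pa U=\pa(fU)-U\pa f$, and hence, by the chain rule, under $C^{1,1}$ changes of coordinates. \qed

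\medskip
\noindent{\bf Proof of Lemma \ref{examples}.}
After multiplying by a cutoff we may assume compact support. In case (a) we multiply the bounds $|\rho_\eps*\mu|\le C\eps^{-1}$ and $\int_{B_r}|\rho_\eps*\mu|\le Cr^n$. In case (b) we have $|\rho_\eps*\pa f|\le C\eps^{-1/2}$. In case (c), H\"older's inequality gives $\int_{B_r}|f|^2\le Cr^{n-1}$. This suffices for $r\ge\eps$. It also gives $|\rho_\eps*f|\le C\eps^{-1}$, which suffices for $r<\eps$.

In case (d), the $3\eps$-neighborhood of $Z$ meets $B_r$ in a set of measure at most $C\eps r^n$. Its characteristic function therefore has norm at most $C\eps^{1/2}$ in $\cM$. Let $\theta$ be smooth, equal to $0$ within $\eps$ of $Z$ and to $1$ outside that neighborhood, with $0\le\theta\le1$ and $|\pa\theta|\le C/\eps$. Put $\theta_l=\theta\,1_{O_l}$, and decompose $R_l=\pa\cdot U_l+V_l$ as in \eqref{dec}. Then $R=\sum_l\theta_lR_l+(1-\theta)R$ satisfies \eqref{dec} with
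\[
U_\eps=\sum_l\theta_lU_l+(1-\theta)F,\qquad V_\eps=\sum_l(\theta_lV_l-U_l\cdot\pa\theta_l)+F\cdot\pa\theta+(1-\theta)F'.
\]
\qed

\medskip
\noindent{\bf Proof of Proposition \ref{gaugeop}.}
The operators are built from derivatives and from averages $\int\chi_1(v)I_v^l\,dv$, where $\chi_1$ is $\chi$ times a monomial and $l=1,2$. The kernel of such an average is
\[
\int_0^\infty s^{l-1-N}\chi_1(z/s)\,ds.
\]
It is supported in $\cC$, smooth away from the origin and homogeneous of degree $l-N$. This proves the assertion about the kernel of $\bT$.

For $\gamma>0$, conjugation replaces $\pa$ by the symbol $i\zeta+\gamma\,dt$ and $I_v$ by $(\gamma v^0+iv\cdot\zeta)^{-1}$. The computations leading to \eqref{proj} become algebraic identities for each $v$, which we integrate against $\chi$. The symbol of the conjugated average is
\[
\int_0^\infty s^{l-1}H(s\zeta,s\gamma)\,ds,\qquad H(\zeta,\gamma)=\int\chi_1(v)e^{-\gamma v^0-iv\cdot\zeta}\,dv.
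\]
Since $\chi_1$ is smooth and $v^0\ge1$ on its support, $H$ and all its derivatives decay rapidly in the closed half-space $\gamma\ge0$. Hence the symbol is smooth there away from the origin, and homogeneous of degree $-l$. Because $l<N$ we may let $\gamma\downarrow0$ by dominated convergence, and the identities extend to $\gamma=0$.

The function $|z|^{1-N}$ is in $L^{p'}$ near the origin because $p>N$, and in $L^2$ near infinity because $N\ge3$. This gives the $L^\infty$ bound in \eqref{tbound}. The other bounds follow from the Mikhlin theorem for $\pa\bT$. \qed

\medskip
\noindent{\bf Proof of Proposition \ref{mult}.}
If $\widehat w$ is supported in $|\zeta|\le2^{l+1}$, then $w=\omega_l*w$, where $\omega_l=2^{lN}\omega(2^l\cdot)$ and $\omega$ is a fixed even Schwartz function. Thus $|w|^2\le C|\omega_l|*|w|^2$. Covering $\Rr^N$ by balls of radius $2^{-l}$ we find $|\omega_l|*|F|^2\le C2^l\|F\|_{\cM}^2$ for any $F$. Consequently
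\begin{equation}\label{bern}
\|w\|_{L^\infty}\le C2^{l/2}\|w\|_{\cM},\qquad \|Fw\|_{L^2}\le C2^{l/2}\|F\|_{\cM}\|w\|_{L^2}.
\end{equation}
The first inequality gives $\|\Delta_jf\|_{L^\infty}\le C$. Interpolating with $L^2$ gives $\|\Delta_jf\|_{L^4(B_1(z))}\le C2^{-j/4}$. We obtain \eqref{trunc} by summation.

For \eqref{multb} we write
\[
(S_Jf)u=\sum_{l\ge0}\big(S_{\min(J,l+2)}f\big)\Delta_lu+\sum_{3\le j\le J}(\Delta_jf)\,S_{j-3}u.
\]
The $l$-th term of the first sum has spectrum in a ball of radius $C2^l$ and $L^2$ norm at most $CJ\|\Delta_lu\|_{L^2}$. As the index $1/2$ is positive, this sum is bounded in $H^{1/2}$ by $CJ\|u\|_{H^{1/2}}$. The $j$-th term of the second sum has spectrum in an annulus $|\zeta|\sim2^j$, and by \eqref{bern}
\[
2^{j/2}\|(\Delta_jf)\,S_{j-3}u\|_{L^2}\le C\sum_{l\le J}2^{l/2}\|\Delta_lu\|_{L^2}\le CJ^{1/2}\|u\|_{H^{1/2}}.
\]
There are at most $J$ terms and they are almost orthogonal, so this sum too is bounded by $CJ\|u\|_{H^{1/2}}$. The norm $\|u\|_{1/2,\gamma}$ is equivalent to $\|u\|_{H^{1/2}}+\gamma^{1/2}\|u\|_{L^2}$, uniformly in $\gamma$. Together with the $L^\infty$ bound this proves \eqref{multb} for the index $1/2$. The index $-1/2$ follows by duality. \qed

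\medskip
\noindent{\bf Proof of Proposition \ref{wave}.}
For (A), the change of variables $z\mapsto\gamma z$ reduces matters to $\gamma=1$. We use Calder\'on's commutator theorem in the form of Coifman and Meyer \cite{cm}: if $P$ has symbol in $S^1_{1,0}$ and $a$ is Lipschitz, then $\|[a,P]\|_{L^2\to L^2}\le C\|\pa a\|_{L^\infty}$, with $C$ depending only on the symbol bounds. We apply it to $q$ and to $\pa\circ q$. Since $\pa\circ[a,q]=[a,\pa\circ q]+(\pa a)q$, the commutator $[a,q]$ maps $L^2$ to $H^1$ with norm at most $CL$. Its adjoint is a commutator of the same kind, so $[a,q]$ also maps $H^{-1}$ to $L^2$. Interpolation gives \eqref{comm}.

For (B), let $f\in C_c^\infty$ and let $w=E^+f$ be the solution of $\pa_\alpha(a^{\alpha\beta}\pa_\beta w)=f$ that vanishes in the far past. It is smooth, and compactly supported on each bounded time interval. The energy
\[
e(t)=\int\big(-a^{00}|\pa_tw|^2+a^{ij}\pa_iw\,\pa_jw\big)\,dx
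\]
is comparable to $\|\pa w(t)\|_{L^2_x}^2$ and obeys $e'\le CLe+C\|f(t)\|_{L^2_x}e^{1/2}$. By the inequalities of Gronwall and Young,
\[
\gamma\|e^{-\gamma t}\pa w\|_{L^2}\le C\|e^{-\gamma t}f\|_{L^2}
\]
when $\gamma\ge CL$. Also $\gamma\|e^{-\gamma t}w\|_{L^2}\le\|e^{-\gamma t}\pa_tw\|_{L^2}$. So $E_\gamma^+=e^{-\gamma t}E^+e^{\gamma t}$ has norm at most $C/\gamma$ from $\|\cdot\|_{0,\gamma}$ to $\|\cdot\|_{1,\gamma}$. Its adjoint is $e^{\gamma t}E^-e^{-\gamma t}$, where $E^-$ is the advanced solution operator, and it obeys the same bound by time reversal. By duality and interpolation $E^+_\gamma$ has norm at most $C/\gamma$ from $\|\cdot\|_{-1/2,\gamma}$ to $\|\cdot\|_{1/2,\gamma}$. This is \eqref{energy} for $u\in C_c^\infty$, and the general case follows by density. \qed

\section{Bounds on differences of solutions}\label{diff}
We consider first two Lipschitz Lorentzian metrics $g_1,g_2$ near the origin of $\Rr^N$, with curvatures in $\cI_{loc}$, for which $\{t=0\}$ is spacelike. We assume that
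\begin{equation}\label{hyp}
g_1=g_2\ \text{ for }t\le0,\qquad \Ric(g_1)-\lambda g_1=\Ric(g_2)-\lambda g_2={\mathcal R},\qquad \supp{\mathcal R}\subset\{t\le0\}.
\end{equation}
The main case is ${\mathcal R}=0$. The more general one will serve for one-sided solutions.

Let $\kappa>0$ be a small constant depending only on $n$. A linear change of variables preserving $\{t\le0\}$ gives $g_l(0)=m$. We replace $g_l(z)$ by $m+\chi_0(z)(g_l(rz)-m)$, where $\chi_0\in C_c^\infty(B_4)$ equals $1$ on $B_3$, and $r$ is so small that
\[
\|g_l-m\|_{W^{1,\infty}(\Rr^N)}\le\kappa^2,\qquad l=1,2.
\]
The new metrics agree on the whole half-space $t\le0$. They satisfy \eqref{hyp} in $B_3$ with the constant $r^2\lambda$, which we call $\lambda$ again. By \eqref{riem} and the Leibniz rule, their curvatures are $\chi_0$ times the rescaled curvatures plus bounded functions of compact support. Hence $\Riem(g_l)\in\cI\cap W^{-1,p}$.

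We look for the gauge in the form $X_l(z)=z+\xi_l(z)$, and we lower the index of $\xi_l$ with $m$. For $X=\id+\xi$ we have $X^*g_l-m=\bD\xi+\cN_l(\xi)$, where
\[
\cN_l(\xi)_{\mu\nu}=m_{\alpha\beta}\,\pa_\mu\xi^\alpha\pa_\nu\xi^\beta+\big((g_l-m)_{\alpha\beta}\circ X\big)\,\pa_\mu X^\alpha\pa_\nu X^\beta.
\]
Let $\eta=\kappa\,\eta_0\,\pa_t$, where $\eta_0\in C_c^\infty(B_1)$ is a fixed function equal to $1$ on $B_{1/2}$. This vector field will bend the initial hypersurface, which localizes the problem. We solve
\begin{equation}\label{fix}
\xi=\eta-\bT\cN_l(\xi).
\end{equation}
Consider the set of $\xi$ supported in $\overline B_5+\cC$ with $\|\xi\|_{(2)}\le2\|\eta\|_{(2)}$. By weak compactness it is complete for the distance given by $\|\cdot\|_{(1)}$. On this set $\|\xi\|_{W^{1,\infty}}\le C\kappa$, so $X$ is a bi-Lipschitz $C^1$ diffeomorphism of $\Rr^N$ and $(g_l-m)\circ X$ is supported in $B_5$. The product and chain rules give
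\[
\|\cN_l(\xi)\|_*+\|\pa\cN_l(\xi)\|_*\le C\kappa^2,\qquad \|\cN_l(\xi)-\cN_l(\xi')\|_*\le C\kappa\|\xi-\xi'\|_{(1)}.
\]
By Proposition \ref{gaugeop}, for small $\kappa$ the right-hand side of \eqref{fix} maps the set to itself and is a contraction. Its fixed point $\xi_l$ obeys
\begin{equation}\label{close}
\|\xi_l-\eta\|_{L^\infty}\le C\kappa^2\le\kappa/4.
\end{equation}
We put
\[
\tilde g_l=X_l^*g_l,\qquad G_l=\tilde g_l-m,\qquad h=\tilde g_2-\tilde g_1.
\]
The tensors $G_l$ belong to $H^1\cap W^{1,p}\subset C^{0,3/4}$, they are supported in $\overline B_5+\cC$, and $|G_l|\le C\kappa$. Equation \eqref{fix} gives $G_l=\bD\eta+\bP\cN_l(\xi_l)$. Applying $\bP$ and using \eqref{proj}, we deduce
\begin{equation}\label{gauge}
G_l=\bD\eta+\bP G_l,\qquad h=\bP h.
\end{equation}

In this gauge the metric has the regularity predicted by its curvature. Indeed, write $\Riem(g_l)$ as in \eqref{dec}, with $U_\eps$ bounded in $L^p$. By the chain rule, each component of $\Riem(\tilde g_l)=X_l^*\Riem(g_l)$ is a finite sum of expressions
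\[
\pa\big(Y\,(U_\eps\circ X_l)\big)-(\pa Y)\,(U_\eps\circ X_l)+Y'\,(V_\eps\circ X_l),
\]
where $Y,Y'$ are smooth functions of $\pa X_l$. They are bounded, and $\pa Y\in L^p$. The middle term is therefore bounded in $L^{p/2}=L^{2N}\subset\cM$, uniformly in $\eps$, and so $\Riem(\tilde g_l)\in\cI$. The quadratic term in \eqref{riem} is in $L^{2N}$ as well. Thus $\bS G_l\in\cI$. For $j\ge1$, \eqref{gauge} and \eqref{proj} give
\[
\Delta_j\pa G_l=\Delta_j\pa\bD\eta+\pa\bK\,\Delta_j\bS G_l.
\]
On frequencies $|\zeta|\sim2^j$ the operator $\pa\bK$ acts by a kernel of $L^1$ norm at most $C2^{-j}$. Using Lemma \ref{class}, and $\pa G_l\in L^p$ for $j=0$, we obtain
\begin{equation}\label{reg}
\|\Delta_j\pa G_l\|_{\cM}\le C2^{-j/2},\qquad j\ge0.
\end{equation}
Here and in the rest of the argument, constants may depend on the two metrics.

The gauge also preserves the common past. Let $\Omega=X_1^{-1}(\{t<0\})$. The function $X_1^0$ increases in the directions of $\cC$, so $\Omega-\cC\subset\Omega$. If $\xi=\xi_1$ on $\Omega$, then $\cN_2(\xi)=\cN_1(\xi_1)$ on $\Omega$, and by the support property of $\bT$ also $\eta-\bT\cN_2(\xi)=\xi_1$ on $\Omega$. Starting the iteration for $\xi_2$ from $\xi_1$, we conclude that
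\[
X_1=X_2\quad\text{and}\quad h=0\qquad\text{on }\Omega.
\]
Consider the error
\[
E=\big(\Ric(\tilde g_2)-\lambda\tilde g_2\big)-\big(\Ric(\tilde g_1)-\lambda\tilde g_1\big)\in H^{-1}(\Rr^N).
\]
It vanishes on $\Omega$. It vanishes on $B_2$ too. To see this, note that its pairing with a test density $\Psi$ supported in $B_2$ is $\langle{\mathcal R},X_{2*}\Psi-X_{1*}\Psi\rangle$. The density $X_{2*}\Psi-X_{1*}\Psi$ is in $H^1$, is compactly supported in $B_3$ and vanishes for $t<0$. It is the $H^1$ limit of its translates to the future, and ${\mathcal R}$ annihilates these. Now \eqref{close} shows that $\{t<-\kappa/4\}\setminus B_1\subset\Omega$. It also shows that the point $X_1^{-1}(0)$, which lies in $B_{1/2}$, has time coordinate at most $-3\kappa/4$. Thus
\begin{equation}\label{gap}
\supp E\subset\{t\ge-\kappa/4\},\qquad X_1^{-1}(0)\in\{t<-\kappa/4\}.
\end{equation}

Subtracting the two equations \eqref{ric} we get
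\begin{equation}\label{heq}
\pa_\alpha(a^{\alpha\beta}\pa_\beta h)+\pa(b_1h)+b_2\,\pa h+b_3h=\bD W-2E.
\end{equation}
Here $a=\tilde g_1^{-1}$, and $W=W(\tilde g_2)-W(\tilde g_1)\in L^2$ vanishes outside $\supp h$. The entries of $b_1$ and $b_2$ are finite sums of products $Hf$. Those of $b_3$ are constants plus finite sums of products $Hff'$. In these products $H$ is a smooth function of $(G_1,G_2)$, and $f,f'$ are components of $\pa G_1$ or $\pa G_2$. Each $H$ is bounded and uniformly $C^{0,3/4}$. Multiplication by $H$ is therefore bounded on $L^2$ and $H^{1/2}$, hence for the norms $\|\cdot\|_{\pm1/2,\gamma}$, uniformly in $\gamma$.

Let $t_0$ be the infimum of $t$ on $\supp h$, and suppose that
\begin{equation}\label{absurd}
t_0<-\kappa/4.
\end{equation}
We write $-\kappa/4=t_0+2\sigma$ with $\sigma>0$, and we set
\[
u=e^{-\gamma(t-t_0)}h,\qquad \gamma=\Lambda J.
\]
The constant $\Lambda\ge\max(1,1/\sigma)$ will be chosen below, and $J$ is any integer so large that $2^J\ge\gamma$. The constants $C$ below are independent of $\Lambda$ and $J$. We have
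\begin{equation}\label{ubasic}
\|u\|_{1,\gamma}\le C\gamma,\qquad \bP_\gamma u=u.
\end{equation}
The second relation follows from \eqref{gauge}, because an exponential weight distributes over the convolution that defines $\bT$.

We truncate the coefficients at frequency $2^{4J}$. Let $a_J=(m+S_{4J}G_1)^{-1}$, and let $b_{i,J}$ be obtained from $b_i$ by replacing each factor $f,f'$ by $S_{4J}f,S_{4J}f'$. Then $|a_J-m^{-1}|$ is bounded by a dimensional constant times $\kappa$, and by \eqref{reg} and \eqref{trunc},
\[
\|\pa a_J\|_{L^\infty}\le CJ,\qquad \|b_{3,J}\|_{L^\infty}\le CJ^2.
\]
Multiplying \eqref{heq} by the weight, we obtain
\begin{equation}\label{ueq}
\pa^\gamma_\alpha(a_J^{\alpha\beta}\pa^\gamma_\beta u)=\bD_\gamma\big(e^{-\gamma(t-t_0)}W\big)-F_1-F_2,
\end{equation}
where
\begin{align*}
F_1&=\pa^\gamma(b_{1,J}u)+b_{2,J}\,\pa^\gamma u+b_{3,J}u,\\
F_2&=\pa^\gamma\big((a-a_J)\pa^\gamma u+(b_1-b_{1,J})u\big)+(b_2-b_{2,J})\pa^\gamma u+(b_3-b_{3,J})u+2e^{-\gamma(t-t_0)}E.
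\end{align*}
We bound the first two terms of $F_1$ by \eqref{multb} and the third in $L^2$:
\begin{equation}\label{f1}
\|F_1\|_{-1/2,\gamma}\le C(J+\gamma^{-1}J^2)\|u\|_{1/2,\gamma}\le CJ\|u\|_{1/2,\gamma}.
\end{equation}
For $F_2$, the H\"older continuity of $G_1$ and \eqref{trunc} give, on every unit ball,
\[
\|a-a_J\|_{L^\infty}+\|b_1-b_{1,J}\|_{L^4}+\|b_2-b_{2,J}\|_{L^4}+\|b_3-b_{3,J}\|_{L^2}\le C2^{-J}.
\]
We have $\pa^\gamma u=e^{-\gamma(t-t_0)}\pa h$, with $h\in L^\infty$ and $\pa h\in L^4$. On $\supp h$ the weight is at most $e^{-(t-t_0)}$, which is summable over the unit lattice cubes that meet $\overline B_5+\cC$. So each of the four products in $F_2$ has $L^2$ norm at most $C2^{-J}$. By \eqref{gap}, in the last term we may multiply the weight by a fixed cutoff supported in $t>t_0+\sigma$. The $H^{-1}$ norm of that term is then at most $C\gamma e^{-\gamma\sigma}\le C\gamma2^{-J}$. Altogether
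\begin{equation}\label{f2}
\|F_2\|_{-1,\gamma}\le C\gamma2^{-J}.
\end{equation}

Now we apply $q=S_J\bP_\gamma$ to \eqref{ueq}. It annihilates the term containing $W$, and $qu=S_Ju$. The coefficients $a_J^{\alpha\beta}$ act as scalars on the components of $u$, so
\[
\pa^\gamma_\alpha(a_J^{\alpha\beta}\pa^\gamma_\beta S_Ju)=\pa^\gamma_\alpha\big([a_J^{\alpha\beta},q]\,\pa^\gamma_\beta u\big)-qF_1-qF_2.
\]
By Proposition \ref{gaugeop} and $2^J\ge\gamma$, the entries of $q$ satisfy the hypothesis of Proposition \ref{wave} (A), uniformly in $J$ and $\gamma$. Moreover $\|qF_2\|_{-1/2,\gamma}\le C2^{J/2}\|F_2\|_{-1,\gamma}$. For large $\Lambda$ we may use \eqref{energy}. Together with \eqref{comm}, \eqref{f1} and \eqref{f2} it gives
\[
\gamma\|S_Ju\|_{1/2,\gamma}\le CJ\|u\|_{1/2,\gamma}+C\gamma2^{-J/2}.
\]
By \eqref{ubasic}, the remaining frequencies obey $\|u-S_Ju\|_{1/2,\gamma}\le C\gamma2^{-J/2}$. We arrive at
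\begin{equation}\label{main}
\|u\|_{1/2,\gamma}\le\frac{C}{\Lambda}\|u\|_{1/2,\gamma}+C\Lambda J\,2^{-J/2}.
\end{equation}
Both uniqueness theorems of this section rest on this inequality.

\begin{thm}\label{past}
Let $g_1,g_2$ be Lipschitz Lorentzian metrics near $0\in\Rr^N$ with curvatures in $\cI_{loc}$. Assume that $\{t=0\}$ is spacelike and that \eqref{hyp} holds. Then there is a $C^{1,1}$ diffeomorphism $\psi$ between neighborhoods of $0$ such that $\psi^*g_2=g_1$, and $\psi=\id$ for $t\le0$.
\end{thm}

\noindent{\bf Proof.}
Suppose that \eqref{absurd} holds. Fix $\Lambda$ so large that the first term on the right of \eqref{main} can be absorbed, and put $c=(\log2)/(4\Lambda)$. Then
\[
\|h\|_{L^2(\{t<t_0+c\})}\le e^{\gamma c}\|u\|_{L^2}\le C\Lambda J\,2^{-J/4}.
\]
Letting $J\to\infty$ we find that $h=0$ for $t<t_0+c$, contrary to the definition of $t_0$. Hence $h=0$ for $t<-\kappa/4$. By \eqref{gap} this half-space is a neighborhood of $X_1^{-1}(0)$. So $\psi=X_2\circ X_1^{-1}$ satisfies $\psi^*g_2=g_1$ near $0$, and it is the identity for $t\le0$. It belongs to $W^{2,p}_{loc}$, and \eqref{chris} shows that it is $C^{1,1}$. Undoing the initial normalization completes the proof. \qed

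\begin{thm}\label{local}
Let $(M_1,g_1)$ and $(M_2,g_2)$ be admissible solutions of \eqref{ein} of dimension $n+1\ge3$. Let $\Sigma$ be $C^{1,1}$ embedded in both as a spacelike hypersurface, with the same Cauchy data $(\bar g,k)$. Then every point of $\Sigma$ has neighborhoods in $M_1$ and $M_2$ that are isometric, by a map equal to the identity on $\Sigma$. The same holds for one-sided admissible solutions with past boundary $\Sigma$.
\end{thm}

\noindent{\bf Proof.}
Choose charts in which $\Sigma=\{t=0\}$, the future side is $t>0$, and the coordinates $x$ on $\Sigma$ are the same. Let $\nu_l(x)$ be the future unit normal for $g_l$. It is Lipschitz. With $0\le\omega\in C_c^\infty(\Rr^n)$ of integral one, define
\[
\psi_l(t,x)=(0,x)+t\int\omega(y)\,\nu_l(x+ty)\,dy.
\]
Integration by parts gives
\[
\pa_t\psi_l=\int\big(\omega-\operatorname{div}(y\omega)\big)\,\nu_l(x+ty)\,dy,\qquad \pa_i\psi_l=e_i-\int\pa_i\omega\;\nu_l(x+ty)\,dy.
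\]
These functions are Lipschitz, and equal $\nu_l$ and $e_i$ at $t=0$. So $\psi_l$ is a local $C^{1,1}$ diffeomorphism that fixes $\Sigma$ and preserves its sides. Pulling back by it changes neither admissibility nor the Cauchy data. We may therefore assume that $g_1=g_2=-dt^2+\bar g$ at $t=0$.

Keep the two metrics for $t\ge0$, and define both of them for $t<0$ as the pull-back of $g_1$ under $(t,x)\mapsto(-t,x)$. The resulting metrics are Lipschitz and agree for $t\le0$. Their curvatures are in $\cI_{loc}$ by \eqref{riem} and Lemma \ref{examples} (d), with $Z=\{t=0\}$. They solve \eqref{ein} for $t\ne0$, so by \eqref{ric}
\[
-2\big(\Ric(g_l)-\lambda g_l\big)=\big(A(g_l)|_{t=0+}-A(g_l)|_{t=0-}\big)\,\delta(t).
\]
The limits from the past agree by construction. The limits from the future agree by \eqref{flux}, because the Cauchy data are the same. Thus \eqref{hyp} holds, and Theorem \ref{past} gives the isometry on $t\ge0$.

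For two-sided solutions we argue in the same way on $t\le0$. Each of the two isometries fixes $\Sigma$ and its unit normal, so its differential on $\Sigma$ is the identity. Together they form a $C^{1,1}$ isometry. \qed

\begin{rem}
By \eqref{riem} and Lemma \ref{examples}, a Lipschitz solution is admissible if it is piecewise $C^{1,1/2}$, up to the boundaries of finitely many pieces separated by Lipschitz hypersurfaces. This covers the solutions of \cite{pen,kp}. A Lipschitz solution is also admissible if its curvature is a measure that gives mass at most $Cr^n$ to balls of radius $r$, whatever its support.
\end{rem}

\begin{rem}
The solutions of Luk and Van de Moortel have the form $e^{-2\phi}g+e^{2\phi}(dx^3)^2$, where $g$ and $\phi$ are locally Lipschitz on $[0,1]\times\Rr^2$ and $\Ric(g)=2\,d\phi\otimes d\phi$. Away from three $C^{1,1}$ null hypersurfaces, $\pa^2\phi$ agrees with a function in $L^\infty_tL^2_x$; see \cite[Section 1.1]{lv1} and \cite[Section 1.1]{lv2}. In dimension three the Ricci tensor determines the curvature algebraically, so $\bS g$ is bounded. By \eqref{riem}, the curvature of the four-dimensional metric is a sum of bounded functions and Lipschitz multiples of $\pa^2\phi$. Lemma \ref{examples} (c), (d) with $n=2$ gives $\pa^2\phi\in\cI_{loc}$, and \eqref{dec} persists when the variable $x^3$ is added. So these solutions are admissible. Theorem \ref{local} applies to them, and the competing solution need not be symmetric.
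\end{rem}

\section{Maximal developments}\label{max}
Fix Cauchy data on a connected manifold $\Sigma$. An \emph{admissible development} is an admissible solution $(M,g)$ in which $\Sigma$ is $C^{1,1}$ embedded as a spacelike hypersurface with these data, in such a way that every inextendible causal curve meets $\Sigma$ exactly once. Then $M$ is the disjoint union of $\Sigma$ and its chronological future and past $I^\pm(\Sigma)$.

We use the following results of causality theory. For Lipschitz metrics the relation $\ll$ is open, and $x\ll y\le z$ or $x\le y\ll z$ implies $x\ll z$ \cite{cg}. In a spacetime with a continuous metric and a Cauchy hypersurface $\Sigma$, the relation $\le$ is closed, the sets $J^\mp(K)\cap J^\pm(\Sigma)$ are compact for compact $K$, and the causal curves in a compact set have uniformly bounded Riemannian length \cite{sam,min}. It follows that each $I^-(y)$ is itself globally hyperbolic. A globally hyperbolic spacetime with a continuous metric carries a $C^1$ function $f$ such that $df$ is positive on future causal vectors and $f\to+\infty$ along every future inextendible causal curve \cite[Theorem 3]{bs}. Replacing $f$ by $e^f$, we may take it positive. (The results on continuous metrics are applied in a smooth structure that is $C^1$ compatible with ours. The result on Lipschitz metrics is local, and is applied in the given charts.)

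Geodesics are not at our disposal, so we first prove directly that isometries are rigid.

\begin{lemma}\label{rigid}
Let $M,M'$ have locally Lipschitz Lorentzian metrics, with $M$ connected. Two local isometries $M\to M'$ that agree on a nonempty spacelike $C^{1,1}$ hypersurface are equal.
\end{lemma}

\noindent{\bf Proof.}
Let $\psi=\id+\xi$ be an isometry of a Lipschitz metric near $0$, with $g(0)=m$, $\xi(0)=0$ and $\pa\xi(0)=0$. Suppose that there is a flat $n$-dimensional disk $D\subset B_1$ such that $\xi=0$ on $rD$ for all small $r$. The equation $\psi^*g=g$ gives $|\bD\xi|\le C(|\xi|+r|\pa\xi|)$ on $B_r$. No nonzero element of the kernel of $\bD$ vanishes on $D$, because an antisymmetric matrix cannot have rank one. So Korn's inequality holds in the form
\[
r^{-1}\|\xi\|_{L^2(B_r)}+\|\pa\xi\|_{L^2(B_r)}\le C\|\bD\xi\|_{L^2(B_r)}.
\]
For small $r$ the two inequalities force $\xi=0$ on $B_r$.

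We apply this to one of the given maps followed by a local inverse of the other. Their differentials agree on the hypersurface, because both preserve its future unit normal. After flattening the hypersurface we see that the interior $O$ of the set where the maps agree is not empty. If $O\ne M$, some coordinate ball contained in $O$ touches $\pa O$. At the point of contact the maps and their differentials agree, and the ball contains disks $rD$ as above. Hence that point lies in $O$, a contradiction. \qed

\medskip
For a point $z$ of a development, let $K(z)$ be the union of the causal curves joining $z$ to $\Sigma$, with $K(z)=\{z\}$ for $z\in\Sigma$. This set is compact and connected, it depends upper semicontinuously on $z$, and $K(w)\subset K(z)$ for $w\in K(z)$. We call an open set $U$ \emph{saturated} if $K(z)\subset U$ for all $z\in U$. For any open $V$, the set
\[
V^\circ=\{z:\ K(z)\subset V\}
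\]
is open and saturated, and it contains $V\cap\Sigma$. A \emph{partial isometry} between developments $M_1$ and $M_2$ is a local isometry $\Phi:U\to M_2$, defined on a saturated set $U\subset M_1$, which is the identity on $U\cap\Sigma$.

A partial isometry is injective and has saturated image. To see this, note that it maps $U\cap I^\pm(\Sigma)$ into $I^\pm(\Sigma)$. Take a causal curve from $\Phi(z)$ to $\Sigma$, and lift it starting at $z$. The lift stays in the compact set $K(z)\subset U$ and has finite length, so the whole curve lifts. The lift ends at the same point of $\Sigma$ as the curve. This shows that $K(\Phi(z))\subset\Phi(U)$. It also shows, by uniqueness of the lift from that endpoint, that $\Phi(z)$ determines $z$. In particular $\Phi^{-1}$ is a partial isometry.

Every component of the intersection of two saturated sets meets $\Sigma$. By Lemma \ref{rigid}, any two partial isometries from $M_1$ to $M_2$ agree where both are defined. So there is a largest one. Its domain contains $\Sigma$, by Theorem \ref{local}.

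\begin{prop}\label{closed}
The graph of the largest partial isometry $\Phi:U\to M_2$ is closed in $M_1\times M_2$.
\end{prop}

\noindent{\bf Proof.}
Let ${\mathcal Z}$ be the closed set of points of the closure of the graph whose first component is not in $U$. We have to show that it is empty. Suppose that $(y,y')\in{\mathcal Z}$. Then $y'\notin\Phi(U)$, by the continuity of $\Phi^{-1}$. So neither point is on $\Sigma$, and we may assume that both lie in its future.

Choose $y_+\gg y$ and $y'_+\gg y'$, and positive functions $f$ on $I^-(y_+)$ and $f'$ on $I^-(y'_+)$ as described above. The sets $\{f\le c\}\cap J^+(\Sigma)$ are compact. Indeed, a sequence in such a set has a limit point $z$ in $J^-(y_+)\cap J^+(\Sigma)$. Then $I^-(z)\subset I^-(y_+)$, and $f\le c$ on $I^-(z)$ because $\ll$ is open. If $z$ were not in $I^-(y_+)$, a timelike curve ending at $z$ would be future inextendible in $I^-(y_+)$ with $f$ bounded, which is impossible. The same holds for $f'$. Consequently $f(z)+f'(z')$ attains a minimum over those $(z,z')\in{\mathcal Z}$ that lie in $I^-(y_+)\times I^-(y'_+)$ and in the future of $\Sigma$. Let $(z_*,z'_*)$ be a minimum point, and take $z_j\in U$ with $z_j\to z_*$ and $\Phi(z_j)\to z'_*$.

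We claim that $\Phi$ extends near $z_*$ as a $C^{1,1}$ map. Use a chart with $z_*=0$ and $g_1(0)=m$. Near $0$ the set $U$ is invariant under motion along past timelike segments, and $0\in\pa U$. Hence locally
\[
U=\{t<\tau(x)\},\qquad \tau\text{ Lipschitz},\qquad\tau(0)=0.
\]
Fix a point $w$ slightly to the past of $0$ on the $t$ axis. For large $j$ the segment from $w$ to $z_j$ is timelike and lies in $U$. The images of these segments are causal curves in a compact subset of $M_2$, so their lengths are bounded. We cover that compact set by finitely many charts and measure norms with a Lipschitz Riemannian metric. For a constant vector $v$, \eqref{chris} gives
\[
\big|\pa_v|d\Phi|\big|\le C\big(|v|+|d\Phi\,v|\big)\,|d\Phi|
\]
almost everywhere. Since $d\Phi$ is locally Lipschitz and the right-hand side is continuous, this holds along every segment in question. By Gronwall's inequality $d\Phi(z_j)$ is bounded.

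As long as $\Phi$ stays in a fixed coordinate ball about $z_*'$, \eqref{chris} also gives $|\pa^2\Phi|\le C(1+|\pa\Phi|)^2$. Any $z\in U$ near $0$ can be joined to $z_j$ by a polygonal path in $U$ of length at most $C|z-z_j|$. Integrating along these short paths, we find that on $U\cap B_r$, with $r$ small, $\Phi$ stays in that ball and $\pa\Phi$, $\pa^2\Phi$ are bounded. Since $U$ has Lipschitz boundary, $\Phi$ has a $C^{1,1}$ extension $\overline\Phi$ to a neighborhood of $0$. Its differential at $0$ is a linear isometry, so $\overline\Phi$ is a local diffeomorphism. This proves the claim.

For $z\in\pa U$ near $0$ we have $(z,\overline\Phi(z))\in{\mathcal Z}$. So the restriction of $f+f'\circ\overline\Phi$ to $\pa U$ has a local minimum at $0$. The differential of this function at $0$ is positive on future causal vectors, and after a Lorentz transformation it is a positive multiple of $dt$. In these coordinates $\tau(x)\ge-o(|x|)$. For small $r$, the function $\tau(x)+|x|^2/(10r)$ vanishes at $0$ and is positive on $|x|=r$. It therefore attains its minimum $\mu$ over $|x|\le r$ at an interior point $x_0$. The hypersurface
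\[
t=\mu-\frac{|x|^2}{10r},\qquad |x|<r,
\]
is smooth and spacelike. It passes through $z_0=(\tau(x_0),x_0)\in\pa U$, and near $z_0$ its open past side lies in $U$.

The admissible solutions $g_1$ and $\overline\Phi^*g_2$ agree on that side. We flatten the hypersurface and apply Theorem \ref{past}. Composing with $\overline\Phi$, we obtain an isometry from a neighborhood $V\subset I^+(\Sigma)$ of $z_0$ into $M_2$, equal to $\Phi$ on the past side. We may choose $V$ with $V\cap U$ connected. By Lemma \ref{rigid}, $\Phi$ then extends to a local isometry on $U\cup V$. A past causal curve from $z_0$ enters the past side of the hypersurface at once, and so remains in $U$ until it reaches $\Sigma$. Thus $z_0\in(U\cup V)^\circ$, which contradicts the maximality of $U$. \qed

\begin{thm}\label{global}
Suppose that Cauchy data on $\Sigma$ have an admissible development. Then they have an admissible development $M$ into which every admissible development embeds isometrically, by a unique map equal to the identity on $\Sigma$. This property determines $M$ up to isometry.
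\end{thm}

\noindent{\bf Proof.}
Developments are second countable, so there is a set $\{M_\alpha\}$ of them that contains an isometric copy of each. Let $\Phi_{\alpha\beta}$ be the largest partial isometry from $M_\alpha$ to $M_\beta$. Identities, inverses and compositions of partial isometries are partial isometries. Hence $z\sim\Phi_{\alpha\beta}(z)$ is an equivalence relation on the disjoint union of the $M_\alpha$. Let $M$ be the quotient. It is connected, it is covered by the open subsets $M_\alpha$, and it inherits from them a $C^{1,1}$ atlas and an admissible metric. It is Hausdorff by Proposition \ref{closed}.

For second countability we adapt the argument of \cite{mar}. The bundle of linear frames over $M$ is a Hausdorff space with a Lipschitz atlas. In its local coordinates $(z,e)$, the forms $e^{-1}dz$ and $e^{-1}(de+\Gamma e)$ are defined almost everywhere, and by \eqref{chris} they do not depend on the chart. The sum of the squares of their components is a measurable Riemannian metric, locally comparable to the Euclidean one. The supremum of $|f(a)-f(b)|$ over locally Lipschitz $f$ with $|df|\le1$ almost everywhere is then a distance that induces the topology of each component of the bundle. A connected, locally Euclidean metric space is second countable. Each component projects onto $M$ by an open map, so $M$ is second countable.

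An inextendible causal curve in $M$ contains an inextendible causal curve of some $M_\alpha$, so it meets $\Sigma$. The identifications preserve the future and the past of $\Sigma$, which therefore remain disjoint open sets. Every crossing of $\Sigma$ by a future causal curve leads from the past to the future, so there is only one crossing. Thus $M$ is an admissible development that contains every $M_\alpha$. The embeddings are unique by Lemma \ref{rigid}. If $M'$ has the same property, the same lemma shows that the embeddings $M\to M'$ and $M'\to M$ are inverse to each other. \qed

\end{document}
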